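# On the extreme values of general L-functions on random intervals of the critical line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show, with no hypothesis on zeros or moments, that an L-function of any degree reaches the height predicted by Fyodorov, Hiary and Keating on almost every interval of the critical line whose length exceeds an explicit constant. For a cuspidal L-function of degree $d\ge2$, $h>(d-2)/(2\pi)$ and $\tau$ uniform on $[T,2T]$, the supremum of $\log|L(1/2+it)|$ on $[\tau-h,\tau+h]$ is at least $\log\log T-\frac34\log\log\log T$, up to an error which is bounded in probability. Under the Riemann hypothesis for $L$, we prove matching upper and lower bounds for the real and imaginary parts of $\log L$, for every $h>0$.

## 1. Introduction

The maximal order of $\zeta$ on the critical line is unknown. There is a wide gap between upper bounds such as Bourgain's $t^{13/84+\epsilon}$ [Bo] and lower bounds such as that of Bondarenko and Seip [BS]. Much more can be said on a typical interval of bounded length. Put
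$$M_T=\log\log T-\tfrac34\log\log\log T .$$
Fyodorov, Hiary and Keating [FHK] made the following prediction.

**Conjecture 1.1.** *For fixed $h>0$ and $\tau$ uniform on $[T,2T]$, the variable $\sup_{|t-\tau|\le h}\log|\zeta(1/2+it)|-M_T$ converges in law.*

Najnudel [N] found the leading order under the Riemann hypothesis, for both the real and the imaginary part of $\log\zeta$. The real part was treated unconditionally in [ABBRS]. Harper [H2] obtained the second term in the upper bound, and Arguin, Bourgade and Radziwiłł [ABR1, ABR2] proved tightness. For random unitary matrices, tightness is proved in [CMN] and convergence in [PZ]. For $\zeta$, convergence remains open; see [LNPZ].

Najnudel asks what happens for other L-functions. The results above draw on information about $\zeta$ which is unavailable in higher degree. For a cuspidal L-function of degree at least three, it is not known that most zeros lie near the critical line, or that $|L(1/2+it)|\le t^\epsilon$ for most $t$. We show that the lower bound, including its second term, holds nevertheless.

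We consider functions given, for $\Re s$ large, by
$$L(s)=\sum_m a(m)m^{-s}=\exp\Big(\sum_m b(m)m^{-s}\Big),$$
where $b$ is supported on prime powers. We assume that for some $\kappa,\delta>0$:

- **(A1)** $b(m)\ll m^{1/2-\delta}$ and $\sum_p\sum_{\nu\ge2}|b(p^\nu)|^2p^{-\nu(1-\delta)}<\infty$.
- **(A2)** $\sum_{p\le x}|b(p)|^2\log p=\kappa x+O(x/\log x)$.
- **(A3)** $L$ continues holomorphically to $\Re s\ge1/2$, apart from a possible pole at $1$, and has polynomial growth there.

Dirichlet L-functions satisfy these conditions. So do Dedekind zeta functions, by Chebotarev's theorem; for a Galois field, $\kappa$ is the degree.

The conditions also hold, with $\kappa=1$, for every unitary cuspidal representation $\pi$ of $\mathrm{GL}(d)$ over $\mathbb Q$, $d\ge2$. The two parts of (A1), for any $\delta<1/(d^2+1)$, are the bound of Luo–Rudnick–Sarnak and Müller–Speh and a theorem of Jiang; both are stated in [J]. Condition (A2) then follows from the prime number theorem for $\pi\times\tilde\pi$ with error $O(xe^{-c\sqrt{\log x}})$, which is given by the zero-free region of [HT].

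Fix $\theta\in(0,1]$. From now on, $\tau$ is uniform on $[T,T+T^\theta]$. Let $\mu=\mu(L,\theta)$ be the infimum of the $\lambda>0$ such that, for some $A$,
$$\mathbb P\big(|L(1/2+i\tau+iu)|\le T^\lambda(1+|u|)^A\text{ for all }u\in\mathbb R\big)\longrightarrow1.\tag{1.1}$$
It is finite by (A3). Our main result is unconditional.

**Theorem 1.2.** *Assume (A1)–(A3), and let $h>2\mu/(\pi\theta)$. For any function $g$ tending to infinity,*
$$\mathbb P\Big(\sup_{|t-\tau|\le h}\log|L(1/2+it)|\ge\sqrt\kappa\,M_T-g(T)\Big)\underset{T\to\infty}{\longrightarrow}1.$$

**Corollary 1.3.** *The conclusion of Theorem 1.2 holds in the following cases.*

1. *$\theta=1$, $L$ is a cuspidal L-function or a Dedekind zeta function of degree $d\ge2$, and $h>(d-2)/(2\pi)$. In particular, $h=1$ is allowed for $d\le8$.*
2. *$\theta=1$, $L$ is the zeta function of an abelian field, and $h>0$.*
3. *$\theta=1/10$, $L=\zeta$ and $h=1$.*

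*For a cuspidal L-function of degree two, $\theta=1$ and any $h>0$, the supremum divided by $\log\log T$ tends to $1$ in probability.*

To state the sharpness of Theorem 1.2, we say that $L$ *satisfies the Riemann hypothesis* if some function
$$\Lambda(s)=(s(s-1))^rQ^s\prod_{i\le d}\Gamma\Big(\frac{s+c_i}2\Big)L(s),\qquad \Re c_i\ge-\tfrac12,$$
is entire of order one, is a unimodular multiple of $\overline{\Lambda(1-\bar s)}$, and vanishes only on the critical line. We define $\log L$ by continuation along horizontal lines, and omit ordinates of zeros from suprema.

**Theorem 1.4.** *Assume (A1)–(A3) and the Riemann hypothesis for $L$. For all $h>0$, $\theta\in(0,1]$ and $\omega\in\{1,i,-i\}$, the variables*
$$\sup_{|t-\tau|\le h}\Re\big(\omega\log L(1/2+it)\big)-\sqrt\kappa\,M_T$$
*are tight as $T\to\infty$.*

Thus the error term in the formula counting the zeros of $L$ has extreme values $\pm\sqrt\kappa M_T/\pi$ on a typical interval, up to a tight error.

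We do not prove Conjecture 1.1, and at the precision of tightness our unconditional result is one-sided.

The closest earlier work is [ABR2], whose plan we follow for the lower bound. One finds points where a walk formed from the primes is high and regular, by Bramson's barrier method [Br] and polynomial approximation of indicators. One then identifies an average of $L$ around such a point with a finite Euler product.

The difficulty in higher degree is that the average also sees values of $L$ outside the interval, which could be as large as a power of $T$. A fixed band-limited kernel, scaled to width $1/\log T$, does not decay fast enough to remove them. We multiply the kernel by an analytic function which is extremely close to $1$ near the centre and gains a power of $T$ outside the interval. It is built from harmonic measure, as in the two-constants theorem. Ramachandra [R] used analytic damping factors for a related purpose, on intervals of length $\gg\log\log T$.

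The upper bound combines the inequalities of Selberg and Soundararajan [Ti, §14.21], [So], Harper's device of stopping at the first large block of primes [H1], and a barrier as in [ABR1].

Section 2 introduces the sums on primes, and Section 3 relates them to averages of $L$. Section 4 compares them with Gaussian variables. Theorem 1.2 and its corollary are proved in Section 5, and Theorem 1.4 in Section 6.

### Questions

- Can the restriction on $h$ be removed in degree at least three?
- Can the upper bound in Theorem 1.4 be proved unconditionally in degree two?

### Notation

We write $\widehat\varphi(\xi)=\int e^{-i\xi v}\varphi(v)\,dv$. The letter $k$ denotes a large integer, and $T$ is always large in terms of $k$. Constants may depend on $L,\theta,h$, but depend on $k$ only when this is indicated. We put
$$\ell=\lfloor\log\log T\rfloor,\qquad n=\ell-k,\qquad r_j=\min(j,\ell-j),\qquad\alpha=1-\frac{3\log\ell}{4\ell}.$$
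Then $\alpha\ell=M_T+O(1)$, and $r_j\ge k$ for $k\le j\le n$.

## 2. Sums on primes

Fix an integer $\nu_0\ge2/\delta$. High prime powers are harmless, since (A1) gives
$$\sum_p\sum_{\nu>\nu_0}|b(p^\nu)|p^{-\nu/2}\log p^\nu<\infty.\tag{2.1}$$
For $j\ge0$, let $\mathcal P_j$ be the set of primes with $e^{j-1}<\log p\le e^j$. For a function $g$ on $[1/3,\nu_0]$, let $|g|_*$ be the sum of its supremum norm and its Lipschitz constant, and put
$$Z_j[g](t)=\sum_{p\in\mathcal P_j}\sum_{\nu\le\nu_0}\frac{b(p^\nu)}{p^{\nu(1/2+it)}}\,g(e^{-j}\log p^\nu).$$
We fix $\omega\in\{1,i,-i\}$ and define
$$Z_j=Z_j[1],\qquad Y_j=\kappa^{-1/2}\Re(\omega Z_j),\qquad S_j=\sum_{k<i\le j}Y_i,$$
$$U_j(t)=\Big(\int_{\mathbb R}\frac{|Z_j(t+ve^{-j})|^2}{(1+|v|)^{4/3}}\,dv\Big)^{1/2}.$$
The quantity $U_j$ controls both changes of weight and changes of $t$.

**Lemma 2.1.** *For all real $t,u$,*
$$|Z_j[g](t)|\ll|g|_*U_j(t),\qquad U_j(t+u)\le(1+e^j|u|)^{2/3}U_j(t),$$
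$$|Z_j[g](t+u)-Z_j[g](t)|\ll|g|_*\,|e^ju|^{2/3}U_j(t).$$

*Proof.* Extend $g$ to a Lipschitz function supported in $[0,\nu_0+1]$, with comparable norm. Then $g=\widehat\psi$ with $\int|\psi|^2(1+v^2)\,dv\ll|g|_*^2$, and $Z_j[g](t)=\int Z_j(t+ve^{-j})\psi(v)\,dv$. Cauchy–Schwarz gives the first bound.

The second follows from $1+|v|\le(1+|v-w|)(1+|w|)$. The third follows from the first two if $|e^ju|\ge1$. Otherwise, apply the first to $g(\xi)(e^{-i\xi e^ju}-1)$. ∎

A *$j$-polynomial* is a finite sum $f(t)=\sum c_qq^{-it}$ over positive rationals $q$ composed of primes of $\mathcal P_j$. For any finite sum over positive rationals, put $\|f\|=\sum|c_q|q_1q_2$, where $q=q_1/q_2$ in lowest terms. This norm is submultiplicative and invariant under translation of $t$.

Write $\widetilde{\mathbb E}f=c_1$. This is the expectation obtained when the $p^{-it}$ are replaced by independent uniform variables $z_p$ on the unit circle. We have $|\log q|\ge1/(q_1q_2)$ for $q\ne1$. Hence $j$-polynomials $f_j$ with distinct indices satisfy
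$$\mathbb E\prod_jf_j(\tau)=\prod_j\widetilde{\mathbb E}f_j+O\Big(T^{-\theta}\prod_j\|f_j\|\Big).\tag{2.2}$$
Both $Y_j$ and $U_j^2$ are $j$-polynomials of norm at most $\exp(Ce^j)$.

**Lemma 2.2.** *For integers $N\ge1$, the moments $\widetilde{\mathbb E}|Z_j|^{2N}$ and $\widetilde{\mathbb E}U_j^{2N}$ are at most $(CN)^N$. For $0<|u|\le1$,*
$$\widetilde{\mathbb E}Y_j^2=\tfrac12+O(e^{-j}),\qquad\widetilde{\mathbb E}[Y_j(t)Y_j(t+u)]\ll e^{-j}/|u|.$$
*Moreover, $\sum_{m\le T}|a(m)|^2/m\ll(\log T)^C$.*

*Proof.* The variable $X_p=\sum_\nu b(p^\nu)p^{-\nu/2}z_p^\nu$ and its truncations are centered and bounded by $\beta_p=\sum_\nu|b(p^\nu)|p^{-\nu/2}$. By (A1), (A2) and Cauchy–Schwarz,
$$\beta_p\ll p^{-\delta},\qquad\sum_{p\in\mathcal P_j}\beta_p^2\ll1.\tag{2.3}$$
Hoeffding's inequality bounds the moments of $Z_j$, and Minkowski's inequality then bounds those of $U_j$.

For $|u|\le1$, (A1) and partial summation in (A2) show that the covariance is
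$$\frac12\int_{e^{j-1}}^{e^j}\cos(u\xi)\frac{d\xi}\xi+O(e^{-j}).$$
We take $u=0$, or integrate by parts. Finally,
$$\sum_{m\le T}\frac{|a(m)|^2}m\le\prod_{p\le T}\mathbb E\,e^{2\Re X_p}\le\exp\Big(2\sum_{p\le T}\beta_p^2\Big)\ll(\log T)^C.\qquad∎$$

## 3. Averaging L

Suppose that $h>2\mu/(\pi\theta)$. Choose $h'\in(0,h)$ and $\lambda>\mu$ such that
$$\vartheta:=\frac{2\lambda}{\pi h'}<\theta,$$
and put $\eta=\min(1,h-h')$. Fix an integer $k_0$ such that $e^{-k_0}\le\theta-\vartheta$ and $\|U_j^2\|\le T^{\theta/4}$ for all $j\le\ell-k_0$. We take $k>k_0$, and set $H=e^{\ell-k_0}$ and $\sigma=e^{-n}$.

Fix a function $\varphi$ with integral $1$, with $\widehat\varphi$ smooth and supported in $[-1,1]$, and with $\varphi(v)\ll e^{-|v|^{3/4}}$. Such a function exists by a theorem of Ingham [In]. Define
$$D(t)=\sum_m\frac{a(m)}{m^{1/2+\sigma+it}}\,\widehat\varphi\Big(\frac{\log m}H\Big).$$

**Proposition 3.1.** *With probability tending to $1$, the bound*
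$$|D(t)|\ll_k1+\sup_{|t'-\tau|\le h}|L(1/2+it')|$$
*holds for all $t\in[\tau,\tau+\eta]$ outside a set of measure less than $1/\log T$.*

*Proof.* Constants may depend on $k$ in this proof. Put
$$K(z)=\frac1{2\pi}\int\widehat\varphi(\xi/H)e^{(z-\sigma)\xi}\,d\xi.$$
Fourier inversion gives $\int K(iu)m^{-iu}\,du=m^{-\sigma}\widehat\varphi(\log m/H)$. Since $\sigma H\le e^k$, integration by parts gives, for every $B$,
$$K(z)\ll_BHe^{H\Re z}(1+H|z|)^{-B}\qquad(\Re z\ge0).\tag{3.1}$$

For $\Re z>0$, the real part of $\frac2\pi\arctan(z/h')$ lies in $(0,1)$. Its boundary value at $iu$ is $0$ if $|u|<h'$ and $1$ if $|u|>h'$. Set
$$\Psi(z)=\frac2\pi\Big(\arctan\frac z{h'}-\frac z{h'}\Big).$$
This function is also holomorphic near $0$, where $\Psi(z)=O(|z|^3)$. Let $N$ be a large fixed integer, let $\Pi$ be the Taylor polynomial of degree $N-1$ of $T^{\lambda\Psi(z)}$ at $0$, and put
$$\Phi(z)=T^{-\lambda\Psi(z)}\Pi(z),\qquad G=(\log T)^{1/3}.$$

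On the disc $|z|\le2/G$, both $T^{\lambda\Psi}$ and its inverse are bounded. Cauchy's estimates give $\Pi(z)\ll(1+G|z|)^N$ everywhere, and $\Phi(z)=1+O(|Gz|^N)$ for $|z|\le1/G$. Consequently,
$$\Phi(z)\ll T^{\vartheta\Re z}(1+G|z|)^N\qquad(\Re z\ge0),\tag{3.2}$$
$$\Phi(iu)\ll T^{-\lambda}(1+G|u|)^N\qquad(|u|>h'),\tag{3.3}$$
and $\Phi(iu)-1\ll|Gu|^N$ for all $u\ne\pm h'$. The last bound and (3.1) imply
$$\int|K(iu)|\,|\Phi(iu)-1|\,du\ll(G/H)^N\ll(\log T)^{-2N/3}.\tag{3.4}$$

For $t\in[\tau,\tau+\eta]$, consider
$$I(t)=\int_{\mathbb R}L(1/2+it+iu)K(iu)\Phi(iu)\,du.$$
On the event in (1.1), the range $|u|>h'$ contributes $O(1)$, by (3.1) and (3.3). Also $\int|K\Phi|\ll1$. Hence $|I(t)|$ satisfies the bound claimed for $|D(t)|$.

Now move the integral to $\Re z=2$, where $z=iu$. This is justified by (A3), (3.1), (3.2) and dominated convergence at the boundary. A possible pole at $z=1/2-it$ contributes $O(1)$, on taking $B$ large. Expanding the Dirichlet series gives
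$$I(t)=\sum_m\frac{a(m)c(m)}{m^{1/2+it}}+O(1),\qquad c(m)=\frac1i\int_{(2)}K(z)\Phi(z)m^{-z}\,dz.$$
Since $e^HT^\vartheta\le T^\theta$, moving the line to the right shows that $c(m)=0$ for $m>T^\theta$. Moving it back to the imaginary axis and using (3.4) gives
$$c(m)=m^{-\sigma}\widehat\varphi(\log m/H)+O\big((\log T)^{-2N/3}\big).$$

Thus $I=D+E+O(1)$, where $E$ is a Dirichlet polynomial of length at most $T^\theta$. By the mean value theorem and Lemma 2.2, for $N$ large enough,
$$\mathbb E\int_0^\eta|E(\tau+u)|^2du\ll(\log T)^{C-4N/3}\ll(\log T)^{-2}.$$
By Markov's inequality, with probability tending to $1$, the set where $|E|>1$ has measure less than $1/\log T$. ∎

Call $t$ *regular* if $U_j(t)\le e^{\max(\ell-j,\,k)/3}$ for all $0\le j\le\ell-k_0$.

**Proposition 3.2.** *If $\omega=1$ and $t$ is regular, then $\log|D(t)|=\sqrt\kappa\,S_n(t)+O_k(1)$.*

*Proof.* Let $F(t)$ be the product of the Euler factors of $L$ at $1/2+\sigma+it$, over the primes $p\le e^H$. The support of $\widehat\varphi$ gives the identity
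$$D(t)=\int F(t+v/H)\varphi(v)\,dv.$$
By (2.1), $\log F$ equals $\sum_{j\le\ell-k_0}Z_j[g_j]$ plus a bounded function with bounded derivative, where $g_j(\xi)=\exp(-\xi e^{j-n})$. We have $|g_j-1|_*\ll e^{j-n}$ for $j\le n$, and $|g_j|_*\ll e^{n-j}$ for $j>n$.

Lemma 2.1 therefore gives $\log|F(t)|=\sqrt\kappa S_n(t)+O_k(1)$. It also gives
$$|\log F(t+u)-\log F(t)|\ll|u|^{2/3}\Big(\sum_{j\le n}e^{(\ell+j)/3}+\sum_{j>n}e^{n+(k-j)/3}\Big)\ll e^{-k/3}|Hu|^{2/3}.$$
By the decay of $\varphi$, we obtain $D(t)=F(t)(1+O(e^{-k/3}))$. ∎

## 4. Comparison with Gaussian variables

Let $\gamma$ denote the centered Gaussian law of variance $1/2$, as well as its products. Take $k<j\le n$. A *cell* of level $j$ is an interval $[q/r_j^2,(q+1)/r_j^2)$, $q\in\mathbb Z$, which meets $[-r_j^{1/20},r_j^{1/20}]$. Put $\Delta_j=r_j^3e^{-j}$, which decreases with $j$.

A *test* of level $j$ is a condition $\mathbf Y_j(t)\in Q_j$ of one of two kinds:

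- $\mathbf Y_j(t)=Y_j(t)$, and $Q_j$ is a cell;
- $\mathbf Y_j(t)=(Y_j(t),Y_j(t+u))$ with $\Delta_j\le|u|\le1$, and $Q_j$ is a product of two cells.

In both cases $\gamma(Q_j)\ge e^{-r_j/100}$, since $k$ is large.

**Lemma 4.1.** *For each test there are $j$-polynomials $f^-\le\mathbf 1_{\mathbf Y_j\in Q_j}\le f^+$ such that*
$$\|f^\pm\|\le\exp(Ce^{j+r_j/2}),\qquad\widetilde{\mathbb E}f^\pm=\gamma(Q_j)\big(1+O(r_j^{-2})\big).$$

*Proof.* Write $r=r_j$, $\epsilon=e^{-r/20}$ and $\Omega=\epsilon^{-2}$. Take a minorant and a majorant of $\mathbf 1_{Q_j}$ with values in $[0,1]$, which are $O(1/\epsilon)$-Lipschitz and agree with it at distance more than $\epsilon$ from the boundary of $Q_j$.

Convolve them at scale $1/\Omega$ with a real Schwartz function of integral $1$ whose Fourier transform has compact support. This changes them by $O(\epsilon)$. The resulting functions $\psi^\pm$ have directional derivatives of order $q\ge1$ bounded by $(C\Omega)^q$.

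Let $N$ be an even integer with $N\asymp e^{r/2}$. To the Taylor polynomial of degree $N-1$ of $\psi^\pm$ at $0$, add
$$\pm\big(C\epsilon+(C\Omega)^N|y|^N/N!\big).$$
Evaluating at $y=\mathbf Y_j$ defines $f^\pm$. The pointwise inequalities and the norm bound follow. By Lemma 2.2,
$$\widetilde{\mathbb E}f^\pm=\widetilde{\mathbb E}\psi^\pm(\mathbf Y_j)+O\big(\epsilon+(C\Omega/\sqrt N)^N\big),$$
where the expectation on the right is over the $z_p$. The error is $O(\epsilon)$.

Lindeberg's method replaces $\mathbf Y_j$ by a Gaussian vector with the same covariance. By (2.3), the cost is
$$\ll\Omega^3\sum_{p\in\mathcal P_j}\beta_p^3\ll\Omega^3\exp(-\delta e^{j-1})\ll\epsilon.$$
By Lemma 2.2, this covariance is $\frac12\mathrm{Id}+O(r^{-3})$. Near $Q_j$, the corresponding density is therefore $1+O(r^{-2})$ times that of $\gamma$. Finally, $\epsilon\ll r^{-2}\gamma(Q_j)$. ∎

**Proposition 4.2.** *Choose one test for each $j$ in a set $\mathcal J\subset(k,n]$, and let $\mathcal E$ be the event that they all hold at $\tau$. Then*
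$$\mathbb P(\mathcal E)=(1+O(1/k))\prod_{j\in\mathcal J}\gamma(Q_j).$$
*If $w_j\ge0$ are $j$-polynomials with distinct indices outside $\mathcal J$, and $\prod\|w_j\|\le T^{\theta/4}$, then*
$$\mathbb E\Big[\mathbf 1_{\mathcal E}\prod w_j(\tau)\Big]\ll\prod_{j\in\mathcal J}\gamma(Q_j)\prod\widetilde{\mathbb E}w_j+T^{-\theta/2}.$$
*The same holds, uniformly, for deterministic translates of $\tau$.*

*Proof.* We have $\sum_{j\le n}e^{j+r_j/2}\ll e^{-k/2}\log T$, so (2.2) applies to products of the $f_j^\pm$ and $w_j$ with error $O(T^{-\theta/2})$. By telescoping,
$$\prod_jf_j^+-\sum_i(f_i^+-f_i^-)\prod_{j\ne i}f_j^+\le\mathbf 1_{\mathcal E}\le\prod_jf_j^+.$$
Take expectations, and use $\sum r_j^{-2}\ll1/k$ and $\prod\gamma(Q_j)\ge e^{-\ell^2}$. ∎

We will sum these estimates over at most $e^{O(\ell^2)}$ choices. The terms $T^{-\theta/2}$ are then negligible, and we omit them.

We also need some facts on Gaussian walks. For $y=(y_j)_{k<j\le n}$, put $W_j=\sum_{k<i\le j}(y_i-\alpha)$. Let $\mathbb Q$ be the law under which the steps of $W$ are independent with law $\gamma$. If a set $E$ depends only on $y_{i+1},\dots,y_j$, then
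$$\gamma(E)=e^{-\alpha^2(j-i)}\,\mathbb E_{\mathbb Q}\big[e^{-2\alpha(W_j-W_i)}\mathbf 1_E\big].\tag{4.1}$$
The definition of $\alpha$ and the concavity of the logarithm give
$$e^{-\alpha^2N}\le e^{-N}(1+N)^{3/2}\quad(0\le N\le\ell),\qquad e^{-\alpha^2(n-k)}\asymp e^{-(n-k)}\ell^{3/2}.\tag{4.2}$$

Finally, we use the ballot estimates (see [AS, Lemma 2.2] and the appendix of [ADH]). For a walk $W'$ started at $0$ with steps of law $\gamma$, and for $x,z\ge0$,
$$\mathbb P\Big(\max_{i\le N}W_i'\le x,\ x-W_N'\in[z,z+1]\Big)\ll\frac{(1+x)(1+z)}{(1+N)^{3/2}},\tag{4.3}$$
$$\mathbb P\Big(\max_{i\le N}W_i'\le1,\ W_N'\ge0\Big)\gg(1+N)^{-3/2}.\tag{4.4}$$

## 5. The lower bound in the main theorem

Let $\mathcal A_0$ be the set of $y$ such that $W_n\ge0$ and
$$|y_j|\le r_j^{1/20},\qquad W_j\le k/10-r_j^{1/10}\qquad(k<j\le n).$$
Let $\mathcal A$ be the union of the products of cells which meet $\mathcal A_0$. Since $\sum r_j^{-2}\le1$, the inequalities for $W$ hold on $\mathcal A$ up to an error of at most $1$. Let $\mathcal A^{(i)}$ be the projection of $\mathcal A$ on the coordinates $j>i$.

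**Lemma 5.1.** *We have $\gamma(\mathcal A)\gg e^{-(n-k)}$. For $k<i\le n$, we have $\gamma(\mathcal A^{(i)})\ll\exp(i-n+k/4-r_i^{1/10})$.*

*Proof.* Let $\mathcal B$ be the event that $W\le1$ throughout and $W_n\ge0$. By (4.4), $\mathbb Q(\mathcal B)\gg\ell^{-3/2}$. We show that most of $\mathcal B$ lies in $\mathcal A_0$.

On $\mathcal B$, the bound on $W_j$ can fail only if $r_j^{1/10}>k/10-1$, which implies $r_j\ge2k$. Split according to the unit interval containing $W_j$, and apply (4.3) before and after time $j$. The probability of $\mathcal B$ and this failure is
$$\ll\sum_{0\le z\le r_j^{1/10}}\frac{(1+z)^2}{j^{3/2}(\ell-j)^{3/2}}\ll r_j^{-6/5}\ell^{-3/2}.$$

Next, condition on $y_j$ and delete that step. By (4.3), the conditional probability of $\mathcal B$ is $O((1+|y_j|)^2\ell^{-3/2})$. Hence
$$\mathbb Q\big(\mathcal B,\ |y_j|>r_j^{1/20}\big)\ll\exp(-r_j^{1/10}/2)\,\ell^{-3/2}.$$
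Summing over $j$ gives $\mathbb Q(\mathcal B\setminus\mathcal A_0)\ll k^{-1/5}\ell^{-3/2}$. The first claim follows from (4.1) and (4.2).

For the second, put $x=k/10+2$. On $\mathcal A^{(i)}$, the reversed walk $W_n-W_{n-q}$, $0\le q\le n-i$, stays above $-x$ and ends above $r_i^{1/10}-x$. By (4.1)–(4.3),
$$\gamma(\mathcal A^{(i)})\ll e^{i-n}\sum_{z\ge\lfloor r_i^{1/10}\rfloor}(1+x)(1+z)e^{-2\alpha(z-x)},$$
which is of the required size. ∎

**Proposition 5.2.** *With probability $1-O(1/k)$, the regular points $t\in[\tau,\tau+\eta]$ such that $S_n(t)\ge\alpha(n-k)-1$ form a set of measure at least $1/\log T$.*

*Proof.* Let $A_u$ be the event that $(Y_j(\tau+u))_{k<j\le n}\in\mathcal A$. Put $\varpi=\gamma(\mathcal A)$ and $J=\int_0^\eta\mathbf 1_{A_u}\,du$. By Proposition 4.2, $\mathbb EJ=\eta\varpi(1+O(1/k))$.

If $|u-u'|\ge\Delta_{k+1}$, the same proposition gives $\mathbb P(A_u\cap A_{u'})=\varpi^2(1+O(1/k))$. Otherwise $\Delta_{i+1}\le|u-u'|<\Delta_i$ for some $k<i\le n$, with the convention $\Delta_{n+1}=0$. Dropping the conditions of level at most $i$ at $u'$ gives
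$$\mathbb P(A_u\cap A_{u'})\ll\varpi\,\gamma(\mathcal A^{(i)}).$$
By Lemma 5.1, these close pairs contribute to $\mathbb EJ^2$ an amount
$$\ll\varpi\sum_i\Delta_i\gamma(\mathcal A^{(i)})\ll\varpi e^{k/4-n}\sum_ir_i^3e^{-r_i^{1/10}}\ll e^{-3k/4}\varpi^2.$$
Chebyshev's inequality now gives $J\ge\eta\varpi/2$ with probability $1-O(1/k)$.

It remains to discard irregular points. For $j\le k$, the condition on $U_j$ holds automatically when $T$ is large. For $k<j\le n$, we replace the test of level $j$, in each product of cells, by the weight $e^{-2(\ell-j)/3}U_j^2$. Since a cell has mass at least $e^{-r_j/100}$, Proposition 4.2 gives
$$\mathbb P\big(A_u,\ U_j(\tau+u)>e^{(\ell-j)/3}\big)\ll\varpi\,e^{r_j/100-2(\ell-j)/3}.$$
For $n<j\le\ell-k_0$, the weight $e^{-2k/3}U_j^2$ gives the corresponding bound $O(\varpi e^{-2k/3})$.

The irregular points counted by $J$ therefore have expected measure $O(e^{-k/2}\varpi)$. With probability $1-O(1/k)$, a set of measure at least $\eta\varpi/4\ge1/\log T$ remains. ∎

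*Proof of Theorem 1.2.* Take $\omega=1$. With probability $1-O(1/k)$, some point given by Proposition 5.2 lies outside the exceptional set of Proposition 3.1. At this point, Proposition 3.2 gives $\log|D(t)|\ge\sqrt\kappa M_T-O_k(1)$. Hence
$$\sup_{|t-\tau|\le h}\log|L(1/2+it)|\ge\sqrt\kappa M_T-O_k(1).$$
Let $T$, and then $k$, tend to infinity. ∎

*Proof of Corollary 1.3.* The approximate functional equation and the mean value theorem [IK, Chapters 5 and 9] give the standard bound
$$\int_{T/3}^{3T}|L(x+it)|^2dt\ll T^{\max(1,d/2)+\epsilon}\qquad\big(|x-\tfrac12|\le1/\log T\big).$$
By subharmonicity on discs of radius $1/\log T$, for $\theta=1$ and integers $|q|\le T/2$,
$$\mathbb E\sup_{|u-q|\le1}|L(1/2+i\tau+iu)|^2\ll T^{\max(0,d/2-1)+\epsilon}\log T.$$
Sum over $q$ with weights $(1+|q|)^{-2}$, and use (A3) for $|u|>T/2$. This gives $\mu(L,1)\le\max(0,(d-2)/4)$, which proves case 1.

The exponent $\mu$ is subadditive under products and vanishes for Dirichlet L-functions when $\theta=1$. This proves case 2. Case 3 follows from $\mu(\zeta,\theta)\le13/84$ and $13/(42\pi)<1/10$.

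For cuspidal $L$ of degree two, the Rankin–Selberg bound $\sum_{m\le x}|a(m)|^2\ll x$ improves the mean square above to $O(T\log T)$. The supremum of $|L|^2$ on our interval then has expectation $O((\log T)^2)$. Markov's inequality gives the matching upper bound at leading order. ∎

## 6. The upper bound under the Riemann hypothesis

Assume the Riemann hypothesis for $L$, and put
$$f(t)=\kappa^{-1/2}\Re\big(\omega\log L(1/2+it)\big),\qquad R_j=\sum_{k<i\le j}e^{2(i-j)/3}U_i.$$

**Lemma 6.1.** *We have $\mu=0$. Moreover, for $t\in[T/2,3T]$ and $k\le j\le n$,*
$$f(t)\le S_j(t)+C_0\big(R_j(t)+e^{\ell-j}\big)+O_k(1).\tag{6.1}$$

*Proof.* Let $e\le x\le T$, $s_0=1/2+4/\log x+it$ and $w(\xi)=\max(0,\min(1,2-2\xi))$. Summing over the zeros $\rho$ of $\Lambda$, put
$$P(s)=\sum_m\frac{b(m)\log m}{m^s}w\Big(\frac{\log m}{\log x}\Big),\qquad\Xi=\sum_\rho\Re\frac1{s_0-\rho}=\frac4{\log x}\sum_\rho\frac1{|s_0-\rho|^2}.$$
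Selberg's explicit formula is obtained by integrating $(L'/L)(s+z)$ against $2(x^z-x^{z/2})/(z^2\log x)$. For $\Im s=t$ and $\Re s\ge\Re s_0$, it gives
$$\Big|\frac{L'}L(s)+P(s)\Big|\le x^{(1/2-\Re s)/2}\big(\Xi+O(1)\big).\tag{6.2}$$
The term $O(1)$ accounts for the poles and the trivial zeros.

The Hadamard product gives $\Xi=\Re(L'/L)(s_0)+O(\log T)$. At $s_0$, the power of $x$ in (6.2) equals $e^{-2}$. Hence both $\Xi$ and $(L'/L)(s_0)$ are $O(|P(s_0)|+\log T)$.

Put $z_\rho=4/((s_0-\rho)\log x)$, so that $|z_\rho|\le1$ and $\sum|z_\rho|^2=4\Xi/\log x$. The Hadamard product also gives
$$\log L(\tfrac12+it)=\log L(s_0)-\frac4{\log x}\frac{L'}L(s_0)+\sum_\rho\big(\log(1-z_\rho)+z_\rho\big)+O(1).$$
For our three values of $\omega$, we have $\Re(\omega(\log(1-z)+z))\le C|z|^2$ on the unit disc. Evaluating $\log L(s_0)$ by integrating (6.2), we obtain
$$\sqrt\kappa f(t)\le\Re\Big(\omega\sum_m\frac{b(m)}{m^{s_0}}w\Big(\frac{\log m}{\log x}\Big)\Big)+O\Big(\frac{|P(s_0)|+\log T}{\log x}\Big).$$

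For $x=\log T$, the right side is $o(\log T)$ by (A1). With (A3), this gives $\mu=0$.

For (6.1), take $\log x=e^j$ and let $w_0(\xi)=e^{-4\xi}w(\xi)$. For $i\le j$, the weights $w_0(\xi e^{i-j})-1$ and $\xi e^{i-j}w_0(\xi e^{i-j})$ have norm $|\cdot|_*\ll e^{i-j}$. Lemma 2.1 and (2.1) finish the proof. ∎

We use the barrier $B_j=\alpha j+r_j^{1/10}$. It increases on $[k,n]$ and is at most $\alpha\ell$.

**Lemma 6.2.** *Let $x\ge0$ and $k\le j\le n$. The set of $y$ whose partial sums are at most $B_i+x$ at all times $i\le j$, and at least $B_j-x$ at time $j$, has $\gamma$-measure $O(\exp(3x-j-r_j^{1/10}))$.*

*Proof.* On this set, $W_i\le k+x+r_i^{1/10}$ for $i\le j$, and $W_j\ge\alpha k+r_j^{1/10}-x$. Suppose that the maximum of $W$ on $[k,j]$ occurs at time $i$ and lies in $[z,z+1]$, where $z\ge0$ is an integer. Apply (4.3) before and after $i$, using $W_j\ge-x$. The $\mathbb Q$-probability is
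$$\ll\frac{(1+z)(1+z+x)^2}{(1+i-k)^{3/2}(1+j-i)^{3/2}}.$$
Summing over $z$ replaces the numerator by $O((k+x+r_i^{1/10})^4)$. Since $r_i\le r_j+\min(i-k,j-i)$ and $4/10<1/2$, the sum over $i$ is
$$\ll(x+r_j)^4(1+j-k)^{-3/2}.$$
By (4.1) and (4.2), the $\gamma$-measure is
$$\ll(x+r_j)^4\exp\big(k-j-2\alpha(\alpha k+r_j^{1/10}-x)\big),$$
which implies the claim. ∎

*Proof of Theorem 1.4.* We start with the lower bound. For $\omega=1$ it is Theorem 1.2, since $\mu=0$. For $\omega=\pm i$, take a point given by Proposition 5.2 which is not the ordinate of a zero. There $R_n\ll e^{k/3}$. Applying (6.1) with $-\omega$ and $j=n$ gives $f(t)\ge M_T-O_k(1)$.

For the upper bound, put $V_j=e^{3(\ell-j)/5}$. By Lemma 2.1, we may enlarge $C_0$ so that $|Y_i|\le C_0U_i$ and, whenever $k<i\le j$ and $|t-t_0|\le e^{-j}$,
$$|S_i(t)-S_i(t_0)|\le C_0R_i(t_0),\qquad\tfrac12U_i(t_0)\le U_i(t)\le2U_i(t_0).\tag{6.3}$$

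Suppose that $f(t_0)>M_T+C_k$ for some $|t_0-\tau|\le h$, where $C_k$ is large in terms of $k$. Let $j\in(k,n]$ be the first index such that
$$U_j(t_0)>V_j\qquad\text{or}\qquad S_j(t_0)+C_0R_j(t_0)>B_j.$$
It exists, by (6.1) at level $n$. Its minimality gives $R_{j-1}(t_0)\ll V_j$.

By (6.3), and by (6.1) at level $j-1$, every $t$ within $e^{-j}$ of $t_0$ has the following property $\mathcal E_j$. First,
$$S_i\le B_i\quad\text{and}\quad U_i\le2V_i\qquad(k<i<j).$$
Second, one of these two cases holds:

- **(I)** $U_j\ge V_j/2$ and $S_{j-1}\ge B_{j-1}-Ce^{\ell-j}$;
- **(II)** $U_j\le2V_j$ and $S_{j-1}\ge B_{j-1}-CR_j$.

We claim that, uniformly in $u$,
$$\mathbb P(\mathcal E_j\text{ holds at }\tau+u)\ll\exp(-j-r_j^{1/10}/2).\tag{6.4}$$

Consider the indices $k<i<j$ in case (I), and $k<i\le j$ in case (II). Call $i$ *ordinary* if $C_0U_i\le r_i^{1/20}$, and then put $z_i=0$. Otherwise call it *exceptional*, and put $z_i=\lceil C_0U_i\rceil$. We split the event according to the values of the $z_i$, and write $\Sigma=\sum z_i$.

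At an ordinary index $i<j$, the variable $Y_i$ lies in a cell, and we use the corresponding test. At an exceptional index, we use the weight
$$w_i=(2C_0U_i/z_i)^{2N_i},\qquad N_i=\lceil z_i^{3/2}\rceil.$$
It is at least $1$ on our event, and Lemma 2.2 gives $\widetilde{\mathbb E}w_i\le\exp(-z_i^{3/2})$. Since $z_i\ll V_i$, we have $\sum N_ie^i\ll e^{-k/10}\log T$. The product of the norms of these weights is thus at most $T^{\theta/8}$.

In case (I), we also use $w_j=(2U_j/V_j)^{2N}$ with $N=\lfloor ce^{\ell-j}\rfloor$. For $c$ small enough,
$$\|w_j\|\le T^{\theta/8},\qquad\widetilde{\mathbb E}w_j\le\exp\big(-c'(\ell-j)e^{\ell-j}\big).$$
Proposition 4.2 therefore applies in both cases.

To sum the masses of the admissible products of cells, fill in each exceptional coordinate $i<j$ with an arbitrary value in $[0,1]$. This costs a factor at most $3^\Sigma$, since $\gamma([0,1])\ge1/3$. The partial sums of the resulting path differ from the $S_i$ by at most $2\Sigma+1$. So Lemma 6.2 applies at time $j-1$. We can take $x\ll\Sigma+e^{\ell-j}$ in case (I). In case (II), $R_j\ll\Sigma+r_j^{1/20}$, so we can take $x\ll\Sigma+r_j^{1/20}$.

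Summation over the $z_i$ contributes a factor at most
$$\prod_{k<i\le n}\Big(1+\sum_{z\ge r_i^{1/20}}e^{Cz-z^{3/2}}\Big)\ll1.$$
The probability in (6.4) is therefore
$$\ll\exp(-j-r_j^{1/10})\Big(\exp\big((C-c'(\ell-j))e^{\ell-j}\big)+\exp(Cr_j^{1/20})\Big).$$
Since $\ell-j\ge k$ is large, this proves (6.4).

If $t_0$ exists, some $\mathcal E_j$ holds on a subset of $[\tau-h-1,\tau+h+1]$ of measure at least $e^{-j}$. By (6.4) and Markov's inequality,
$$\mathbb P\Big(\sup_{|t-\tau|\le h}f(t)>M_T+C_k\Big)\ll\sum_{r\ge k}\exp(-r^{1/10}/2).$$
The right side tends to $0$ as $k\to\infty$. ∎
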